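# The halo conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the halo conjecture in every dimension. For each $p>1$ there is a translation and dilation invariant basis of open sets whose halo function is comparable to $u^p$ and which does not differentiate $L^p$. More generally, every growth rate $\Phi$ with $\Phi(u)/u^p$ nondecreasing gives a counterexample, and we find the exact integrability condition that replaces the conjectured one. The conjecture also fails for the halo functions $u\log^a u$, $a\ge4$. There we show that the triple logarithm in the theorem of Sjölin and Soria is sharp.

## 1. Introduction

In this paper an *invariant basis* is a nonempty family $\mathcal B$ of nonempty bounded open subsets of $\mathbb R^d$ that is closed under translations and dilations. It *differentiates* $f$ if, for almost every $x$, the averages of $f$ over the sets $U\in\mathcal B$ containing $x$ tend to $f(x)$ as $\operatorname{diam}U\to0$. The upper limit of these averages is $\overline Df(x)$. Put
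$$
M_{\mathcal B}f(x)=\sup_{x\in U\in\mathcal B}\frac1{|U|}\int_U|f|,\qquad
\varphi(u)=\sup_{0<|E|<\infty}\frac{|\{M_{\mathcal B}1_E>1/u\}|}{|E|}\quad(u>1),
$$
and $\varphi(u)=u$ on $[0,1]$. This is the *halo function* of $\mathcal B$.

For planar rectangles of a fixed slope, $\varphi(u)\asymp u\log u$, and the basis differentiates $L\log L$ but not $L^1$. Karagulyan [K] characterized the sets of slopes at which one integrable function can have infinite upper derivative while being differentiated at all other slopes. The general problem behind such results is to decide which functions a given invariant basis differentiates. The proposed answer appears in de Guzmán's 1975 book [G].

**Halo conjecture.** An invariant basis with finite halo function differentiates every $f$ with $\int\varphi(|f|)<\infty$.

### Previous results

- Busemann and Feller [BF] showed that $\varphi$ is finite exactly when $\mathcal B$ differentiates $L^\infty$. Such a basis is called a *density basis*.
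- Moriyón proved the conjecture when $\varphi(u)\asymp u$; see [G].
- If $\varphi(u)=O(u\log^au)$, Soria [S] showed that $\mathcal B$ differentiates $L\log^aL\log\log L$. Sjölin and Soria [SS] improved this to $L\log^aL\log\log\log L$.
- Hagelstein and Stokolos [HS] showed that an invariant density basis of convex sets differentiates $L^p$ for some $p<\infty$.
- Without invariance, bases with prescribed ranges of $p$ go back to Hayes; see [FKR]. Berezhnoi and Novikov [BN] constructed bases that differentiate a Lorentz space but not the corresponding Orlicz space, which answers a version of the halo problem negatively. I have seen only the abstract of [BN], which makes no claim of invariance. The conjecture above is listed as open in the later papers [BH] and [H].

### New results

**Theorem 1.** Let $d\ge1$ and $p>1$. Let $\Phi:[1,\infty)\to[1,\infty)$ satisfy $\Phi(1)=1$, with $\Phi(u)/u^p$ nondecreasing. There is an invariant basis $\mathcal B$ in $\mathbb R^d$, consisting of finite unions of open boxes, with the following properties.

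1. $\Phi(u/C)\le\varphi(u)\le\Phi(Cu)$ for $u\ge C$, where $C=C(p,d)$.
2. Let $h\ge0$ be nonincreasing and integrable on $(0,1]$. If
$$
\sum_{j\ge0}2^{-j}h\big(1/\Phi(2^j)\big)<\infty,\tag{1.1}
$$
then $\mathcal B$ differentiates every function supported in $(0,1)^d$ with decreasing rearrangement $h$. Otherwise some such function $f\ge0$ has $\overline Df=\infty$ at every point of $(0,1)^d$.
3. There is an integrable $f\ge0$ with $\int\varphi(\lambda f)<\infty$ for every $\lambda>0$ and $\overline Df=\infty$ at every point of $(0,1)^d$.

For $\Phi(u)=u^p$, condition (1.1) defines the Lorentz space $L^{p,1}$. So this basis differentiates $L^{p,1}$ but no $L^{p,s}$ with $s>1$. For $\Phi(u)=e^{2u-2}$ we get an invariant density basis that differentiates no $L^p$ with $p<\infty$. Thus convexity cannot be dropped from [HS].

For $u\log^au$ the Lorentz and Orlicz classes coincide. The conjecture fails there for a different reason.

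**Theorem 2.** For every $a\ge4$ there is an invariant basis in $\mathbb R$ with $\varphi(u)\asymp u\log^au$ as $u\to\infty$ and with the following property. If $\Psi$ is nondecreasing, $\Psi(0)=0$, and
$$\Psi(u)=o(u\log^au\,\log\log\log u),$$
then some integrable $f\ge0$ has $\int\Psi(f)<\infty$ and $\overline Df=\infty$ almost everywhere on $(0,1)$.

Our sets are not convex, and we do not settle the conjecture for convex bases.

### Method

The difficulty is invariance. Slightly dilated copies of a thin set behave like tubes in different directions, and Besicovitch compression tends to make $\varphi$ infinite. We avoid this by thinning an interval randomly, by a constant factor at each of many widely separated scales. A single kernel then controls both the overlaps and the unions of homothetic copies.

The union bound adapts Lyons's percolation theorem [L], by the left-to-right argument of Benjamini, Pemantle and Peres [BPP]. Bateman and Katz [BK] used Lyons's theorem to construct Kakeya sets, and Łaba and Pramanik [LP] used random Cantor sets in differentiation theory. Our selection argument is modelled on Córdoba and Fefferman [CF]. The divergent functions superpose periodized examples, as in [K].

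Besides the Hardy–Littlewood theorem we use two standard results.

- *McDiarmid's inequality* [M]. If $F$ is a function of independent variables and changing the $i$th changes $F$ by at most $c_i$, then $\mathbb P(|F-\mathbb EF|>\delta)\le2\exp(-2\delta^2/\sum c_i^2)$.
- *Ryff's theorem* [R]. An integrable $F\ge0$ on $(0,1)$ equals $F^*\circ\pi$ a.e., where $F^*$ is its decreasing rearrangement and $\pi$ preserves measure.

Constants $C$ are absolute in Sections 2–4 and may later depend on $p,d,a$. For an interval $I$, $cI$ is its closed concentric dilate.

## 2. Preliminaries

A *homothety* is a map $g(y)=z_g+t_gy$ of $\mathbb R$ with $t_g>0$. Put
$$\rho(g,h)=\frac{|z_g-z_h|+|t_g-t_h|}{\max(t_g,t_h)}.$$
This is unchanged when $g$ and $h$ are composed on the left with the same homothety. If $\rho(g,h)\le1/2$, then
$$
\tfrac12\le t_g/t_h\le2,\qquad |h^{-1}g(y)-y|\le2\rho(g,h)\quad(0\le y\le1).\tag{2.1}
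$$
Consequently
$$
\rho(g,h),\ \rho(h,h')\le\delta\le\tfrac12\quad\Longrightarrow\quad\rho(g,h')\le4\delta.\tag{2.2}
$$

For $0<\gamma\le1/3$, let $X_\gamma(g,h)$ be the interval of those $x\in g[0,1]\cap h[0,1]$ with $|g^{-1}x-h^{-1}x|<\gamma\rho(g,h)$. Then
$$|X_\gamma(g,h)|\le6\gamma\min(t_g,t_h).\tag{2.3}$$
Indeed, if $t_g\le t_h$, then $h^{-1}g(y)-y=\alpha+\beta y$ with $|\alpha|+|\beta|=\rho$. If this has modulus less than $\gamma\rho$ at some $y\in[0,1]$, then $|\beta|\ge\rho/3$. So such $y$ fill an interval of length at most $6\gamma$.

**Lemma 3.** Fix $k$, and let $P$ be a large integer. Consider at most $k$ random subsets of $[0,1)$, each a union of grid intervals of length $P^{-6}$. Assume that their joint restrictions to the grid intervals of length $P^{-5}$ are independent. With probability tending to $1$ as $P\to\infty$,
$$\big|\,|I\cap Y|-\mathbb E|I\cap Y|\,\big|\le1/P$$
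simultaneously for all intervals $I\subset[-3,3]$ and all Boolean combinations $Y$ of at most $k$ homothetic copies of these sets with ratios in $[1/2,P]$.

*Proof.* Changing one of the $P^5$ independent restrictions changes $|I\cap Y|$ by at most $kP^{-4}$. For fixed parameters, a deviation larger than $1/(2P)$ therefore has probability at most $2\exp(-P/(2k^2))$.

We may assume that all translations have size at most $P+3$. A net of mesh $P^{-8}$ for the homotheties and the endpoints of $I$ then has polynomially many points. In every realization $|I\cap Y|$ is $2P^6$-Lipschitz in each parameter, and so is its expectation. A union bound over the net finishes the proof. ∎

We shall fix realizations for which this conclusion holds. Probabilities and expectations will still refer to the random model, with all homotheties frozen. Since Lemma 3 is uniform, it applies to homotheties that depend on the fixed realization.

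## 3. The random sets

Fix powers of two $1=\omega_0>\omega_1>\cdots$ and put $\Omega_j=[\omega_{j+1},\omega_j)$, so that $\omega_j/2\le|\Omega_j|\le\omega_j$. Let $q=3/4$. Define integers $0=\nu_0\le\nu_1\le\cdots$ by
$$q^{\nu_j+1}<2^j\omega_j\le q^{\nu_j}.$$

For each *generation* $n\ge1$, let an integer $N=N_n>\nu_n$ be given. Choose a power of two $L=L_n$ and set
$$K=\lceil2q^{-N}\rceil,\qquad P=P_n=L^N,\qquad \ell_m=P^{-5}L^{-m},\qquad D_j=N-\nu_j.$$
We take $L$ sufficiently large in terms of $n$, $N$ and $\omega_{n+1}$, and such that
$$L_n\ge P_{n'}^6\qquad(n'<n).\tag{3.1}$$

A *cell of level $m$*, $0\le m\le N$, is an interval $[i\ell_m,(i+1)\ell_m)\subset[\omega_{n+1},1)$ with $i\in\mathbb Z$. To every cell of level less than $N$ attach fair bits $\xi_0,\dots,\xi_L$, all independent. Its $c$th child, $1\le c\le L$, is *marked* if $(\xi_{c-1},\xi_c)=(0,1)$. A child is unmarked with probability $q$, and two adjacent children are never both marked.

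Let $R_m$ consist of the points $y\in\Omega_j$, $j\le n$, whose cells of levels $1,\dots,\min(m,D_j)$ are all unmarked. A cell of level $m$ *survives* if it lies in $R_m$. Put
$$R=R_N,\qquad T_j=R\cap\Omega_j,\qquad R^+=R\cup[0,q^N].$$

We fix a realization with two properties:

- Lemma 3 holds for $R_0,\dots,R_N,T_0,\dots,T_n$, with $k=K(N+1)+n+1$.
- The number of unmarked children of each cell of level less than $N$ differs from $qL$ by at most $qL/(2N)$.

The second property has probability tending to $1$ by McDiarmid's inequality, because the number of cells is polynomial in $L$. It implies that
$$
\tfrac12q^{D_j-m}\le\frac{|T_j\cap Q|}{|Q|}\le2q^{D_j-m}\tag{3.2}
$$
for every surviving cell $Q\subset\Omega_j$ of level $m\le D_j$. Hence $\frac3{16}2^{-j}q^N\le|T_j|\le2\cdot2^{-j}q^N$, and
$$2^{-j}/22<|T_j|/|R|<11\cdot2^{-j}.\tag{3.3}$$

For the rest of this section fix $j\le n$ and write $T=T_j$, $D=D_j$. For $\sigma\ge0$, let $m(\sigma)$ be the largest $m\in\{0,\dots,D\}$ with $\sigma\le\ell_m$, or $0$ if there is none. Define
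$$\kappa(\sigma)=q^{D-m(\sigma)},\qquad\kappa(g,h)=\kappa(\rho(g,h)).$$
The function $\kappa$ is nonincreasing and satisfies $\kappa(L\sigma)\ge q\kappa(\sigma)$. It equals $1$ for $\sigma\le\ell_D$ and $q^D$ for $\sigma>\ell_1$.

**Lemma 4 (density).** For all $x$ and $\sigma>0$,
$$|T\cap[x-\sigma,x+\sigma]|\le18\sigma\kappa(\sigma).$$
Suppose that $\sigma\le|\Omega_j|$, and that either $x\in T$, or $x\in\overline{\Omega_j}$ and $\sigma>\ell_0$. Then
$$|T\cap[x-\sigma,x+\sigma]|\ge\sigma\kappa(\sigma)/18.$$

*Proof.* The case $\sigma\le\ell_D$ is immediate.

Let $\ell_{m+1}<\sigma\le\ell_m$ with $m<D$. The cells of level $m+1$ that meet the interval have total length at most $4\sigma$, so (3.2) gives the upper bound. Now let $x\in T$. Among the children of its level-$m$ cell, those contained in the interval form a run of $k\ge1$ cells, with $(k+2)\ell_{m+1}\ge\sigma$. At least $\max(1,\lfloor k/2\rfloor)\ge k/3$ of them survive. These have total length at least $\sigma/9$, and (3.2) gives the lower bound.

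For $\sigma>\ell_0$, argue in the same way with the level-$0$ cells of $\Omega_j$, all of which survive. ∎

**Lemma 5 (intersections).** Let $s\le K$, and let $g_1,\dots,g_s$ satisfy $t_{g_1}\le t_{g_v}\le Pt_{g_1}$. Put $X=\bigcup_{u<v}X_{1/L}(g_u,g_v)$. Then
$$\Big|\bigcap_{v=1}^sg_vT\setminus X\Big|\le4|g_1T|\prod_{v=2}^s\Big(2\max_{u<v}\kappa(g_u,g_v)\Big).$$

*Proof.* Normalize $g_1=\mathrm{id}$, and call the product $\Pi$. Take $x\in\bigcap_vg_v\Omega_j\setminus X$. Put $y_v=g_v^{-1}x$ and $m_v=\max_{u<v}m(\rho(g_u,g_v))$.

If $m_v<D$, then $|y_v-y_u|>\ell_{m_v+2}$ for all $u<v$. So the cells containing $y_v$ of levels $m_v+2,\dots,D-1$ contain no earlier $y_u$. Different cells carry independent bits. Since $q^{-2}<2$,
$$\mathbb P(y_1,\dots,y_s\in T)\le q^D\prod_{v\ge2}q^{D-m_v-2}\le q^D\Pi.$$
The expected measure is thus at most $|\Omega_j|q^D\Pi$.

The set $\Omega_j\setminus X$ is a union of at most $K^2$ intervals. The error from Lemma 3 is at most $K^2/P$, and for large $L$ this is at most $|\Omega_j|q^{KN}\le|\Omega_j|q^D\Pi$. Finally, $|\Omega_j|q^D\le2|T|$. ∎

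For a cell $Q$ and a point $y$ in the same level-$0$ cell, let $Q\wedge y$ be the level of the smallest cell containing both.

**Lemma 6 (percolation).** Let $y_1,\dots,y_k\in R_0$. Let $\mathcal V$ be a family of cells of level at most $D$ such that
$$\sum_iq^{D-Q\wedge y_i}\ge q\qquad(Q\in\mathcal V),$$
the sum being over those $i$ for which $Q\wedge y_i$ is defined. Then
$$\mathbb P(\text{some }Q\in\mathcal V\text{ survives})\le11\sum_i\mathbb P(y_i\in R_D).$$

*Proof.* Keeping only maximal cells, we may assume that the cells are disjoint. Let $\mathcal V'$ consist of those $Q$ for which at least half of the sum comes from points in $Q$ or to its right. Let $\mathcal E_Q$ be the event that $Q$ is the leftmost surviving cell of $\mathcal V'$. It depends only on the marks of cells that contain $Q$ or lie to its left.

If $y\in Q$, the marks strictly inside $Q$ are independent of $\mathcal E_Q$. So $\mathbb P(y\in R_D\mid\mathcal E_Q)\ge q^{D-Q\wedge y}$.

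Suppose instead that $y$ is to the right of $Q$, in the $c$th child of their smallest common cell. The bit $\xi_c$ of that common cell is independent of $\mathcal E_Q$, as are all the bits attached to the $c$th child and its descendants. If $\xi_c=0$, this child is unmarked. Hence $\mathbb P(y\in R_D\mid\mathcal E_Q)\ge\frac12q^{D-Q\wedge y}$.

The events $\mathcal E_Q$ are disjoint, so
$$\sum_i\mathbb P(y_i\in R_D)\ge\frac q4\,\mathbb P(\text{some }Q\in\mathcal V'\text{ survives}).$$
For $\mathcal V\setminus\mathcal V'$, use the rightmost surviving cell and the event $\xi_{c-1}=1$. Since $8/q<11$, the lemma follows. ∎

Call $g$ and $h$ *close* if $\rho(g,h)\le\ell_1$.

**Lemma 7 (unions).** Let $H$ be a set of at most $K$ homotheties with pairwise $\rho\le1/2$. Let $G$ be the set of all $g$ with
$$\sum_{h\in H\text{ close to }g}\kappa(g,h)\ge1.$$
Then $\bigcup_{g\in G}gR^+$ lies in a set of measure at most $Cq^D\sum_{h\in H}t_h$.

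*Proof.* Normalize so that $\mathrm{id}\in H$. By (2.1), the intervals $g[0,q^N]$ lie in $\bigcup_hh[-q^N,2q^N]$. It remains to cover the sets $gR$.

Let $X$ be the set of $x$ such that, for some $h\in H$ and $m<D$, the point $h^{-1}x$ lies in $[-1,2]$ and within $2\ell_{m+1}$ of $\ell_m\mathbb Z$. Then $|X|\le CKN/L$.

Given $g\in G$, put $m_{h'}=m(\rho(g,h'))-1\ge0$ for each $h'\in H$ close to $g$. Choose $h$ for which $m=m_h$ is largest. Let $\mathcal N$ be the set of all pairs $(h,m)$ obtained in this way, and put
$$Y=\bigcup_{(h,m)\in\mathcal N}hR_m.$$
If $x\in gR\setminus X$, then (2.1) shows that $g^{-1}x$ and $h^{-1}x$ lie in the same cell of level $m$. Hence $gR\subset X\cup Y$.

Fix $x\notin X$. Suppose that $(h,m)\in\mathcal N$ arises from $g$ and that $h^{-1}x\in R_0$. Let $Q$ be the level-$m$ cell containing $h^{-1}x$. By (2.1), $g^{-1}x\in Q$. Likewise, for every $h'$ close to $g$, the point $h'^{-1}x$ lies in the level-$m_{h'}$ cell containing $g^{-1}x$, and this cell contains $Q$. Therefore
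$$\sum_{h'}q^{D-Q\wedge h'^{-1}x}\ge q\sum_{h'\text{ close to }g}\kappa(g,h')\ge q.$$
Lemma 6 gives $\mathbb P(x\in Y)\le11\sum_{h\in H}\mathbb P(x\in hR_D)$. Also
$$\mathbb E|R_D|=\sum_{i\le n}|\Omega_i|q^{\min(D,D_i)}\le q^D+\sum_i2^{-i}q^N\le3q^D.$$
Integrating in $x$ and applying Lemma 3, we get
$$|X\cup Y|\le33q^D\sum_ht_h+2|X|+1/P.$$
For large $L$ the last two terms together are at most $q^N$. ∎

## 4. The covering estimate

For a pair $(n,g)$, the symbols $gT_j$ and $gR^+$ refer to the sets of generation $n$. The following estimate is uniform over all generations and scales.

**Proposition 8.** Let $j\ge0$ and $0<\beta<1$. Let $\mathcal F$ be a finite family of pairs $(n,g)$ with $n\ge j$ and $|E\cap gT_j|>\beta|gT_j|$. Then
$$\Big|\bigcup_{\mathcal F}gR^+\Big|\le\frac{C\log^4(e/\beta)}{\beta\,\omega_j}|E|.$$

*Proof.* The *block* of $(n,g)$ is $(n,\lfloor\log_{P_n}t_g\rfloor)$. Splitting $\mathcal F$ in two, we may assume that all the second entries have the same parity. Within one generation, two ratios $t_g$ then differ by a factor less than $P$ if the blocks agree, and by a factor more than $P$ otherwise.

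**Step 1: selection.** Go through $\mathcal F$ in order of nonincreasing $t_g$. Denote the selected pairs by $(n_i,g_i)$, $i=1,2,\dots$, and write
$$t_i=t_{g_i},\qquad A_i=g_iT_j,\qquad I_i=g_i\Omega_j,\qquad\theta_i(\sigma)=\kappa(\sigma/t_i),$$
with the parameters of generation $n_i$. Select $(n,g)$ unless the pairs already selected satisfy one of these conditions:

- **(a)** $\sum_i|A_i\cap I|>|I|/324$ for some interval $I\supset g\Omega_j$.
- **(b)** $\sum_i\kappa(g,g_i)\ge1$, summed over the $g_i$ that are in the block of $(n,g)$ and close to $g$.

Put $Z=\sum_i1_{A_i}$. The failure of (a) on $9I_k$ gives the following.

> (∗) Let $\sigma=|I_k|$. Consider indices $i<k$ such that the lower bound of Lemma 4 applies to $A_i$, with radius $\sigma$, at a point within $3\sigma$ of $I_k$. The sum of $\theta_i(\sigma)$ over these indices is at most $1/2$.

Suppose that several closed intervals $\overline{I_i}$ from one block share a point, and let $k$ be the last index. Then $|I_k|/t_i>|\Omega_j|/P>\ell_0$, so (∗) applies with $\theta_i=q^D$. Thus
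$$\text{no point lies in more than }2q^{-D}\le K\text{ intervals }\overline{I_i}\text{ of one block.}\tag{4.1}$$

If $i<k$ and $I_i$ meets $I_k$, then $\overline{I_i}$ contains an endpoint of $I_k$. So there are at most $4q^{-D}$ such $i$ in the block of $k$. Those for which $g_i$ is not close to $g_k$ have $\kappa(g_i,g_k)=q^D$. Together with the failure of (b), this gives
$$\sum_{\substack{i<k\text{ in the block of }k\\ I_i\cap I_k\ne\emptyset}}\kappa(g_i,g_k)\le5.\tag{4.2}$$

**Step 2: the selected sets control the union.** We claim that
$$\Big|\bigcup_{\mathcal F}gR^+\Big|\le\frac C{\omega_j}\int Z.\tag{4.3}$$
A selected pair has $|g_iR^+|\le Cq^Dt_i\le C|A_i|/\omega_j$.

If $(n,g)$ satisfies (a), the Hardy–Littlewood maximal function of $Z$ exceeds $|\Omega_j|/648$ on $g[0,1]$. The weak $(1,1)$ inequality accounts for these pairs.

For (b), join two selected homotheties of the same block when $\rho\le\ell_0$. By (2.2), a connected set with at most $K+1$ elements has pairwise $\rho\le4^K\ell_0<|\Omega_j|/4$. By (2.1), its intervals $I_i$ share a point. So (4.1) shows that every component has at most $K$ elements, with pairwise $\rho\le1/2$.

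By (2.2), all the $g_i$ occurring in (b) for a given $g$ lie in one component. Applying Lemma 7 to each component proves (4.3).

**Step 3: overlap within a block.** Let $Z_b$ be the part of $Z$ coming from a block $b$. Let $X_b$ be the union of the $X_{1/L}(g_i,g_k)$ over pairs in $b$ with $I_i\cap I_k\ne\emptyset$. By (2.3), for large $L$,
$$|X_b|\le\frac{12K}L\sum_{k\in b}t_k\le2^{-K}\int Z_b.$$
Since $Z_b\le K$, the integral of $\binom{Z_b}s$ over $X_b$ is at most $\int Z_b$.

Off $X_b$, expand $\binom{Z_b}s$ as a sum over $i_1>\dots>i_s$ with pairwise intersecting intervals, and apply Lemma 5. Sum over $i_s$, then $i_{s-1}$, and so on. By (4.2), the sum over $i_v$ contributes a factor at most $10(v-1)$ for $v\ge2$. Hence
$$\int\binom{Z_b}s\le10^ss!\int Z_b\qquad(s\ge1).\tag{4.4}$$

**Step 4: overlap between blocks.** Each $A_i$ is a disjoint union of images of level-$D$ cells. Call these the *atoms* of $A_i$, and let $\lambda_i$ be their length. By (3.1),
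$$|I_i|\le L_n\lambda_i\qquad(n>n_i).\tag{4.5}$$
We claim that every atom $Q$ of $A_i$ satisfies
$$\sum_{\substack{k\text{ not in the block of }i\\ \lambda_k\le\lambda_i}}|A_k\cap3Q|\le56|Q|.\tag{4.6}$$
Write $\lambda=\lambda_i$, and consider only those $k$ in the sum for which $A_k$ meets $3Q$.

Those with $|I_k|\le\lambda$ have $I_k\subset5Q$. Condition (a) failed on $5Q$ for the last of them, so together they contribute at most $2\lambda$.

Let $\mathcal K$ be the set of the remaining indices, for which $|I_k|>\lambda$. Suppose that some $k\in\mathcal K$ has $n_k<n_i$. Then (4.5) gives $|I_k|\le L_{n_i}\lambda<|I_i|$. So $i<k$ and $\theta_i(|I_k|)\ge q>1/2$. This contradicts (∗), applied at a point of $Q$. Therefore $n_k\ge n_i$ for all $k\in\mathcal K$.

Let $k^*=\max(\mathcal K\cup\{i\})$ and $\sigma=|I_{k^*}|$. Then $\lambda<\sigma\le|I_i|$. All the sets involved meet $3Q$, so (∗) gives $\sum_{\mathcal K}\theta_k(\sigma)\le3/2$. There are two cases.

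- If $n_k>n_i$, then $\sigma\le L_{n_k}\lambda$ by (4.5). Hence $\theta_k(\lambda)\le\theta_k(\sigma)/q$.
- If $n_k=n_i$, then $t_k<t_i/P$, so $\lambda/t_k>\ell_0$. Hence $\theta_k(\lambda)=\theta_k(\sigma)$.

Thus $\sum_{\mathcal K}\theta_k(\lambda)\le2$. Lemma 4 gives $|A_k\cap3Q|\le27\lambda\theta_k(\lambda)$, which proves (4.6).

Let $Y(x)$ be the number of blocks with $Z_b(x)>0$. Any $s$ of these blocks give atoms $Q_1,\dots,Q_s$ containing $x$. Ordered by nonincreasing length, they satisfy $Q_{v+1}\subset3Q_v$. Summing $|Q_s|$ over all such chains and iterating (4.6), we get
$$\int\binom Ys\le56^{s-1}\int Z.\tag{4.7}$$

**Step 5: conclusion.** Since $Z\le Y\max_bZ_b$, we have $Z^r\le Y^{2r}+\sum_bZ_b^{2r}$. Every integer $z\ge0$ satisfies $z^{2r}\le\sum_{s=1}^{2r}s^{2r}\binom zs$. So (4.4) and (4.7) give
$$\int Z^r\le(Cr)^{4r}\int Z\qquad(r=2,3,\dots).$$
By Hölder's inequality,
$$\beta\int Z\le\int_EZ\le(Cr)^4|E|^{1-1/r}\Big(\int Z\Big)^{1/r}.$$
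Taking $r=2+\lfloor\log(1/\beta)\rfloor$ gives $\int Z\le C\beta^{-1}\log^4(e/\beta)|E|$. Now apply (4.3). ∎

## 5. Proof of Theorem 1

Let $1/\omega_j$ be the largest power of two not exceeding $\Phi(2^j)$. Then
$$\omega_{j+1}\le\omega_j/2<1/\Phi(2^j)\le\omega_j,$$
so (1.1) is equivalent to $\sum2^{-j}h(\omega_j)<\infty$. Take $N_n=\nu_n+1$. Let $\mathcal B$ consist of all translates and dilates of the sets $R^\circ\times(0,1)^{d-1}$ of all generations, where $R^\circ$ is the interior of $R$.

**Upper bound for $\varphi$.** First let $d=1$. Given $u>1$, let $J$ be the least integer with $2^J\ge22u$, and put
$$\beta_j=2^{j-J-1}(J-j+1)^{-2}\qquad(0\le j\le J).$$
Both $\sum_{j>J}11\cdot2^{-j}$ and $\sum_{j\le J}11\cdot2^{-j}\beta_j$ are at most $1/(2u)$. By (3.3), if $|E\cap gR|>|gR|/u$, then $|E\cap gT_j|>\beta_j|gT_j|$ for some $j\le\min(J,n)$.

Every compact subset of $\{M_{\mathcal B}1_E>1/u\}$ is covered by finitely many such sets $gR^\circ$. Proposition 8 and the inequality $\Phi(2^j)\le2^{-p(J-j)}\Phi(2^J)$ give
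$$\varphi(u)\le C\sum_{j\le J}\Phi(2^j)\,2^{J-j}(J-j+1)^6\le C\Phi(44u).$$

For $d\ge2$, let $F$ be this one-dimensional maximal function of $1_E$, taken in the first variable. By Fubini's theorem, for $1/(2u)\le\alpha<1$,
$$|\{F>\alpha\}|\le C\Phi(44/\alpha)|E|\le C(u\alpha)^{-p}\Phi(88u)|E|.$$
The function $M_{\mathcal B}1_E$ is bounded by the Hardy–Littlewood maximal function of $F$ in the other variables. Hence
$$|\{M_{\mathcal B}1_E>1/u\}|\le Cu\int_{\{F>1/(2u)\}}F\le C\Phi(88u)|E|.$$
Since $C\Phi(v)\le\Phi(Cv)$ for $C\ge1$, we have $\varphi(u)\le\Phi(Cu)$ for all $u>1$.

**Lower bound for $\varphi$.** Let $0<x<1$ and let $n$ be large. The level-$0$ cell containing $x$ meets $R^\circ$. So $x\in R^\circ+z$ for some $|z|<\ell_0$. For every $j\le n$,
$$|(R+z)\cap\Omega_j|\ge|T_j|-\ell_0\ge|T_j|/2>2^{-j}|R|/44.\tag{5.1}$$
Testing on $\Omega_j\times(0,1)^{d-1}$ gives $\varphi(44\cdot2^j)\ge1/\omega_j\ge\Phi(2^j)/2$. This proves part 1.

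**Convergence.** Let $\Gamma$ be a cube and let $|E|\le\omega_j$. The upper bound for $\varphi$ gives $|\{M_{\mathcal B}1_E>\alpha\}|\le C(2^j\alpha)^{-p}$ for $\alpha\ge C2^{-j}$. Hence
$$\int_\Gamma M_{\mathcal B}1_E\le C_\Gamma2^{-j}.$$

Let $f$ have rearrangement $h$ satisfying (1.1). The sets $E_j=\{|f|>h(\omega_j)\}$ have measure at most $\omega_j$. Truncate $f$ at height $h(\omega_J)$ and apply Lusin's theorem. This gives a continuous $f_J$ and a set $E'$ with $|E'|\le\omega_J$ such that, almost everywhere,
$$|f-f_J|\le2h(\omega_J)1_{E'}+\sum_{j\ge J}h(\omega_{j+1})1_{E_j}.$$
So both $f-f_J$ and $M_{\mathcal B}(f-f_J)$ tend to $0$ in $L^1(\Gamma)$. Since $\mathcal B$ differentiates continuous functions, it differentiates $f$.

**Divergence.** It suffices to treat $d=1$, since in higher dimensions we can use a function of $x_1$ on the cube. Suppose that (1.1) fails. Choose disjoint finite sets $J_s$ of indices with $\sum_{j\in J_s}2^{-j}h(\omega_j)\ge s$. Extend $f_s=\sum_{j\in J_s}h(\omega_j)1_{\Omega_j}$ with period $1$, and put
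$$F(x)=\sup_{s\ge1}f_s(sx)\qquad(0<x<1).$$

Each $x\in(0,1)$ has $sx\notin\mathbb Z$ for infinitely many $s$. For each such $s$, (5.1) provides a member of $\mathcal B$ containing $x$, of diameter at most $1/s$, on which $F$ has average at least $s/44$. Thus $\overline DF(x)=\infty$. Moreover,
$$|\{F>\lambda\}|\le\sum_{j:\,h(\omega_j)>\lambda}|\Omega_j|\le|\{h>\lambda\}|.$$
So $F^*\le h$ almost everywhere. Write $F=F^*\circ\pi$ by Ryff's theorem. Then $f=h\circ\pi\ge F$ proves part 2.

For part 3, take $h=2^j/(j+1)$ on $(\omega_{j+1},\omega_j]$. It is nonincreasing and integrable, and (1.1) fails. For fixed $\lambda$ and large $j$,
$$\omega_j\,\varphi\Big(\frac{\lambda2^j}{j+1}\Big)\le\omega_j\,\Phi\Big(\frac{C\lambda2^j}{j+1}\Big)\le2\Big(\frac{C\lambda}{j+1}\Big)^p.$$
Hence $\int\varphi(\lambda h)<\infty$, and part 2 applies. ∎

## 6. Proof of Theorem 2

We attach small random sets to translates of $T_0$. Their masses follow the cyclic harmonic pattern which shows that $L^{1,\infty}$ is not normable.

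### The basis

In Section 3 take $\omega_j=2^{-j}$. In generation $n$ put
$$W=\lceil2^{2an}\rceil,\qquad B=nW,$$
and let $N$ be the least integer with $q^N\le1/B$. Let $T=T_0\subset[1/2,1)$, and let $\varepsilon$ be the power of two in $(q^N/4,q^N/2]$. Then
$$\frac1{6B}\le|T|\le\frac1B,\qquad\frac1{6B}\le\varepsilon\le\frac1{2B}.$$
From now on $n$ runs over the powers of two above a large constant $n_0(a)$. Every large integer $k$ lies in $(n,2n]$ for exactly one such $n$.

If $\tau$ is uniform on $[0,\varepsilon]$ and $x\in[1/2,3/4]$, Lemma 4 gives $\mathbb P(x\in T-\tau)\ge1/(48B)$. Taking $B$ independent samples, we find $\tau_1,\dots,\tau_B\in[0,\varepsilon]$ with
$$\Big|\bigcup_i(T-\tau_i)\Big|\ge c_0:=\tfrac14(1-e^{-1/48}).\tag{6.1}$$

For $n<k\le2n$ and $1\le i\le B$, let $\sigma_{ik}\in\{1,\dots,n\}$ be congruent to $i+k$ modulo $n$. Put
$$\mu_k=2^{-2^k},\qquad w_k=2^{ak},\qquad\delta_k=\frac{\mu_k}{w_k\varepsilon},\qquad p_{ik}=\frac{w_k}{W\sigma_{ik}}\le1.$$
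For $n\ge n_0$ we have $\sum_k\delta_k\le1$ and
$$2B\delta_k\exp(2^k/4)\le1.\tag{6.2}$$

Let $P_*$ be a power of two, large in terms of all the parameters of generation $n$. Divide $[0,\varepsilon)$ into intervals of length $P_*^{-5}$. Independently, give each interval the colour $k$ with probability $\delta_k$, and otherwise no colour. Let $E_k$ be the union of the intervals of colour $k$. Put each of these into $V_{ik}$ with probability $p_{ik}$, independently for all intervals and all $i$.

Fix a realization satisfying Lemma 3, with parameter $P_*$, for these sets and up to $2B$ copies. For $\mu_k\le\beta\le1$ we then have, within a factor of $2$,
$$|E_k\cap[0,\beta\varepsilon]|\approx\frac{\beta\mu_k}{w_k},\qquad|V_{ik}\cap[0,\beta\varepsilon]|\approx\frac{\beta\mu_k}{W\sigma_{ik}}.\tag{6.3}$$

Let $U_i\subset[0,1]$ be the interior of $(T-\tau_i)\cup\bigcup_kV_{ik}$. Then $1/(6B)\le|U_i|\le2/B$ and $U_i+\tau_i\subset R^+$. The basis consists of all homothetic copies of the sets $U_i$, for all our $n$.

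### The halo function

**Lemma 9.** Fix $k$ and $0<\alpha<1$. For every finite family of pairs $(i,g)$ with $|E\cap gV_{ik}|>\alpha t_g/B$,
$$\Big|\bigcup gU_i\Big|\le C\,2^{(a-1)k}\,\alpha^{-1}\log(e/\alpha)\,|E|.$$

*Proof.* The Hardy–Littlewood inequality gives the bound $2B|E|/\alpha$. So we may assume $\alpha\ge e^{-B}$.

*Selection.* Go through the family in order of nonincreasing $t_g$. Select $(i,g)$ unless one of the following holds:

- **(a)** Some point of $g[0,1]$ lies in $h[0,1]$ for at least $B$ selected pairs $(i',h)$.
- **(b)** A selected pair $(i,h)$, with the same $i$, has $\rho(g,h)\le\ell_N$.
- **(c)** $g[0,\varepsilon]$ meets $h[0,\varepsilon]$ for a selected $h$ with $t_h>P_*t_g$.

In case (a), $gU_i\subset\{\sum_h1_{h[-1,2]}\ge B\}$. In case (b), $gU_i$ lies within $2\ell_Nt_h$ of $h((T-\tau_i)\cup[0,\varepsilon])$. In case (c), $gU_i\subset h[-\varepsilon,2\varepsilon]$. Hence
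$$\Big|\bigcup gU_i\Big|\le\frac CB\sum_{\text{selected}}t_h.\tag{6.4}$$
By (a), no point lies in more than $B$ of the selected intervals $h[0,1]$.

*Thinning.* Join two selected pairs when $\rho\le1/P_*$. As in Step 2 of Proposition 8, each component has at most $B$ elements, with pairwise $\rho\le4^B/P_*\le\ell_N$. By (b), each index $i$ occurs at most once in a component.

From a component with $m$ elements, discard those with $\sigma_{ik}\le m/(2W)$. Each value of $\sigma_{ik}$ is taken by exactly $W$ indices $i$, so at most $m/2$ elements are discarded. Ratios within a component differ by a factor at most $2$. Thus (6.4) holds, with a larger constant, for the sum over the retained pairs. The retained pairs of each component satisfy
$$\sum p_{ik}\le2w_k.\tag{6.5}$$

*Overlap.* Fix a retained pair $(i,g)$ and normalize $g=\mathrm{id}$. List the retained pairs $(i',h)$, up to and including this one, for which $h[0,\varepsilon]$ meets $[0,\varepsilon]$. There are at most $2B$ of them, and by (c) their ratios lie in $[1,P_*]$. Let $Z=\sum1_{hV_{i'k}}$, summed over the list.

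Apply (2.3) with $\gamma=P_*^{-4}$. Outside a set of $x$ of measure at most $24B^2P_*^{-3}$, points $h^{-1}x$ from different components never lie in the same colouring interval. For such $x$, group the terms of $Z(x)$ according to the colouring interval containing $h^{-1}x$. The groups are independent, and each satisfies (6.5).

Put $\lambda=2^k/(16w_k)\le1$. Using $e^\lambda-1\le2\lambda$ and (6.2), we get
$$\mathbb Ee^{\lambda Z(x)}\le\big(1+\delta_ke^{4\lambda w_k}\big)^{2B}\le e.$$
Let $\Theta=\lambda^{-1}(2+\log(1/\alpha))$. Markov's inequality and Lemma 3 give
$$|\{x\in[0,\varepsilon]:Z(x)>\Theta\}|\le\frac{\alpha\varepsilon}e+\frac{24B^2}{P_*^3}+\frac1{P_*}\le\frac\alpha{2B},$$
because $\alpha\ge e^{-B}$ and $P_*$ is large.

Undo the normalization, and remove from each retained $gV_{ik}$ the part where its function $Z$ exceeds $\Theta$. What remains meets $E$ in measure at least $\alpha t_g/(2B)$. No point lies in more than $\Theta$ of the remaining sets, as one sees by considering the last one containing it. Therefore $\sum t_g/B\le2\Theta|E|/\alpha$, and (6.4) finishes the proof. ∎

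Let $u$ be large, and suppose that $|E\cap gU_i|>|gU_i|/u$. Then either
$$|E\cap g(T-\tau_i)|>\frac{|gT|}{2u}\qquad\text{or}\qquad\sum_k|E\cap gV_{ik}|>\frac{t_g}{12uB}.$$
By Proposition 8 with $j=0$, the sets $gU_i$ of the first kind cover measure at most $Cu\log^4u\,|E|$.

For the second kind, let $J\ge0$ be least with $\sum_{k>J}2k\mu_k\le1/(24u)$. Then $2^J\le C\log u$. By (6.3), $|V_{ik}|\le2k\mu_k/B$. So for some $k\le J$ the hypothesis of Lemma 9 holds with $\alpha=1/(48u(J-k+1)^2)$. These sets cover measure at most
$$Cu\log u\sum_{k\le J}2^{(a-1)k}(J-k+1)^3\,|E|\le Cu\log^au\,|E|.$$
As $a\ge4$, we have $\varphi(u)\le Cu\log^au$.

For the lower bound, take $E=E_k\cap[0,\beta\varepsilon]$ with $\mu_k\le\beta\le1$. By (6.3), $E$ has density at least $\beta\mu_k/4$ in every $U_i$ of its generation. By (6.1), $\varphi(u)\ge c_0uw_k/10$ at $u=5/(\beta\mu_k)$. These values of $u$ fill $[5/\mu_k,5/\mu_{k+1}]$, where $\log^au\asymp w_k$. Thus $\varphi(u)\asymp u\log^au$.

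### The divergent function

Put
$$F_n=\frac1{n\log n}\sum_{n<k\le2n}\mu_k^{-1}1_{E_k}.$$
For fixed $i$, the numbers $\sigma_{ik}$ run through $1,\dots,n$. So (6.3) gives
$$\frac1{|U_i|}\int_{U_i}F_n\ge\frac1{4\log n}\sum_k\frac1{\sigma_{ik}}\ge\frac14.\tag{6.6}$$

Fix an integer $s\ge1$ and let $n\to\infty$. The value of $sF_n$ on $E_k$ tends to infinity uniformly in $k$ and is eventually at most $1/\mu_k$. Its logarithm is then at most $2^k$, and its triple logarithm is at most $\log(2n)$. Hence
$$\int\Psi(sF_n)\le o(1)\sum_{n<k\le2n}\frac{\mu_k}{w_k}\cdot\frac{s\,2^{ak}\log(2n)}{\mu_k\,n\log n}=o(1).$$
Also $\int sF_n\to0$. Choose $n_s$ so that $\int\Psi(sF_{n_s})$, $\int sF_{n_s}$ and $|\{F_{n_s}>0\}|$ are all at most $2^{-s}$. Extend $F_{n_s}$ with period $1$ and put
$$f(x)=\sup_{s\ge1}\,sF_{n_s}(sx)\qquad(0<x<1).$$
At almost every point only finitely many terms are nonzero. Thus $\int f\le1$ and $\int\Psi(f)\le1$.

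Let $G_s$ be the set of $x\in(0,1)$ for which the fractional part of $sx$ lies in one of the sets $U_i$ of generation $n_s$. By (6.6), $\overline Df=\infty$ on $G=\limsup G_s$. By (6.1), every interval $I\subset(0,1)$ satisfies
$$|G\cap I|\ge\limsup_s|G_s\cap I|\ge c_0|I|.$$
By the Lebesgue density theorem, $G$ has full measure in $(0,1)$. ∎

## References

[BF] H. Busemann, W. Feller, Zur Differentiation der Lebesgueschen Integrale, *Fund. Math.* 22 (1934), 226–256.

[BH] O. Beznosova, P. Hagelstein, Continuity of halo functions associated to homothecy invariant density bases, *Colloq. Math.* 134 (2014), 235–243.

[BK] M. Bateman, N. H. Katz, Kakeya sets in Cantor directions, *Math. Res. Lett.* 15 (2008), 73–81.

[BN] E. I. Berezhnoi, A. V. Novikov, The halo problem in the theory of differentiation of integrals, *Izv. Math.* 66 (2002), 659–681.

[BPP] I. Benjamini, R. Pemantle, Y. Peres, Martin capacity for Markov chains, *Ann. Probab.* 23 (1995), 1332–1346.

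[CF] A. Córdoba, R. Fefferman, A geometric proof of the strong maximal theorem, *Ann. of Math.* 102 (1975), 95–100.

[FKR] M. Fraccaroli, D. Kosz, L. Roncal, On differentiation of integrals in Lebesgue spaces, arXiv:2505.05425.

[G] M. de Guzmán, *Differentiation of Integrals in $\mathbb R^n$*, Lecture Notes in Math. 481, Springer, 1975.

[H] P. Hagelstein, Current perspectives on the Halo Conjecture, *Adv. Nonlinear Stud.* (2025), doi:10.1515/ans-2023-0157.

[HS] P. Hagelstein, A. Stokolos, Tauberian conditions for geometric maximal operators, *Trans. Amer. Math. Soc.* 361 (2009), 3031–3040.

[K] G. A. Karagulyan, A complete characterization of R-sets in the theory of differentiation of integrals, *Studia Math.* 181 (2007), 17–32.

[L] R. Lyons, Random walks, capacity and percolation on trees, *Ann. Probab.* 20 (1992), 2043–2088.

[LP] I. Łaba, M. Pramanik, Maximal operators and differentiation theorems for sparse sets, *Duke Math. J.* 158 (2011), 347–411.

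[M] C. McDiarmid, On the method of bounded differences, in *Surveys in Combinatorics, 1989*, Cambridge Univ. Press, 148–188.

[R] J. V. Ryff, Measure preserving transformations and rearrangements, *J. Math. Anal. Appl.* 31 (1970), 449–458.

[S] F. Soria, Note on differentiation of integrals and the halo conjecture, *Studia Math.* 81 (1985), 29–36.

[SS] P. Sjölin, F. Soria, Remarks on a theorem by N. Yu. Antonov, *Studia Math.* 158 (2003), 79–97.
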